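\documentclass[12pt,english]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[main=english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathfrak{k}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Every highly connected graph is a stationary geodesic net in every closed Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for each $n\ge2$ there is a number $k(n)$ such that every $k(n)$-connected graph is the model of a dense family of stationary geodesic nets in every closed Riemannian $n$-manifold. The metric is arbitrary. These nets contain no closed geodesics, and they approximate every ergodic measure of the geodesic flow. For $n\ge3$ the dense family can be taken embedded, if the required connectivity is allowed to depend on the metric.
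\end{abstract}

\section{Introduction}

The circle can be realized as a closed geodesic in every closed Riemannian manifold, by the theorem of Lyusternik and Fet~\cite{LF}. Recent preprints produce infinitely many closed geodesics on all spheres~\cite{OAI} and on all simply connected closed manifolds~\cite{SC}. On surfaces, Irie~\cite{Irie} showed that closed geodesics are dense for a generic metric, and Liu--Ures~\cite{LU} obtained generic density in the unit tangent bundle. The last statement is false without genericity. For example, if a surface contains a band $d\varphi^2+a^2\cos^2\varphi\,d\theta^2$, $|\varphi|<\varepsilon$, with $a$ irrational, then an open set of unit vectors generates no closed geodesic.

One can ask the same questions with another graph $\Gamma$ in place of the circle. A \textit{stationary $\Gamma$-net} maps the edges of $\Gamma$ to geodesic segments and gives them positive integer multiplicities, so that the unit tangent vectors balance at each vertex. Nabutovsky--Rotman~\cite{NR} found short stationary nets in all closed manifolds. For generic metrics, Liokumovich--Staffa~\cite{LS} proved that stationary nets are dense, and Li--Staffa~\cite{LiS} and Staffa~\cite{Staffa} proved equidistribution. These are min-max results. They do not prescribe the graph, and the nets may turn out to be closed geodesics.

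Much less is known about nets of a given shape. Hass--Morgan~\cite{HM} realized the $\theta$-graph on nearly round two-spheres, and Cheng~\cite{Cheng} realized bouquets of loops on certain convex hypersurfaces. Nabutovsky--Parsch~\cite[Section 2]{NP} asked which shapes occur, and whether every closed manifold carries a stationary net that contains no closed geodesic. The closest earlier result is due to Talipov~\cite{Talipov}. He proved that for a generic metric in dimension $n\ge3$, the embedded stationary nets that are not unions of closed geodesics are dense. To our knowledge, no graph other than the circle was known to be realizable, without edges collapsing or overlapping, for all metrics in a given dimension.

We show that almost all graphs are. Call a net \textit{free of tangencies} if its vertices are distinct points and the velocity curves of its edges, taken with both orientations, are pairwise disjoint embedded arcs in the unit tangent bundle $SM$. Edges may then cross, but they never overlap or continue one another, and the net contains no closed geodesic (Lemma~\ref{lem:noclosed}). A net $G$ defines a probability measure $\mu(G)$ on $SM$: take arclength on these arcs, counted with multiplicity, and normalize. For a measure $\nu$ on $SM$, let $\bar\nu$ be the average of $\nu$ and its image under $v\mapsto-v$.

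\medskip
\textbf{Main Theorem.} Let $(M^n,g)$, $n\ge2$, be a connected smooth Riemannian manifold that is closed, or complete and of finite volume.
\begin{enumerate}
\item[(a)] There is a number $k=k(n)$, depending only on $n$, with the following property. For every $k$-connected graph $\Gamma$, the union of the stationary $\Gamma$-nets free of tangencies is dense in $M$. Moreover, for every ergodic invariant probability measure $\nu$ of the geodesic flow there are such $\Gamma$-nets $G_i$ with $\mu(G_i)\to\bar\nu$ weakly.
\item[(b)] If $M$ is closed and $n\ge3$, there is a number $k=k(M,g)$ such that for every $k$-connected graph $\Gamma$, the union of the \textit{embedded} stationary $\Gamma$-nets free of tangencies is dense in $M$.
\end{enumerate}

Thus one fixed graph, such as the complete graph on $k(n)+1$ vertices, satisfies an ergodic closing lemma in every closed $n$-manifold, and the metric does not have to be perturbed. The band above shows that the circle does not have this property. By ergodic decomposition, the tangent vectors of $\Gamma$-nets are dense in $SM$, and the normalized Liouville measure is a limit of the measures of finite unions of $\Gamma$-nets. Since a large random graph is $k$-connected with probability tending to one, the theorem applies to almost all graphs.

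Forgetting the shape, we also get positive answers to the existence question of Nabutovsky--Parsch, to the conjecture at the end of~\cite{LS} that there are always infinitely many stationary nets, and to the density question for arbitrary surfaces in~\cite[Section 11]{BM}. If crossings are declared to be vertices, the nets in (a) become embedded. So the theorem of~\cite{Talipov} holds for every metric, and also for $n=2$.

Some hypothesis on $\Gamma$ is needed. In a flat torus, adding the balancing conditions on one side of a bridge shows that no graph with a bridge occurs. Our connectivity bound is far from optimal, and the method says nothing about the $\theta$-graph or other trivalent graphs. It gives no bound on lengths or multiplicities.

\textbf{Outline.}
In Section~\ref{sec-2} we allow real weights of either sign and describe some ways of modifying a net. Section~\ref{sec-3} contains the proof. We first build a net of bounded size, with signed weights, that is rigid and nondegenerate modulo Killing fields. This uses no global existence theorem: a linear algebra argument reduces it to the fact that certain vector fields are Killing. Next we make the weights positive. By Poincar\'e recurrence, each edge can be prolonged to an almost smooth geodesic triangle, and rigidity absorbs the small errors at the corners. We then enlarge the resulting graph to $\Gamma$ by adding light edges. Finally, nondegeneracy lets us make the weights rational.

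The use of a light edge against heavy ones, with a rational ratio of weights, appears in~\cite{Talipov}. Stresses, flexes and their second-order theory come from the study of tensegrities; see Connelly--Whiteley~\cite{CW}. The enlargement step uses Tutte's spring embeddings~\cite{Tutte} and four results on graphs, stated in Section~\ref{sec-3}.

\section{Geodesic nets}\label{sec-2}

Throughout, $M$ is as in the Main Theorem, and graphs are finite and simple.

\begin{definition}
Let $\Gamma=(V,E)$ be a graph. A \textit{$\Gamma$-net} consists of points $x_v\in M$, $v\in V$, and, for each edge $e=ab$, a nonconstant unit speed geodesic segment $\gamma_e$ joining $x_a$ to $x_b$. Let $u_{v,e}$ be the unit vector at $x_v$ pointing into $\gamma_e$. A net with multiplicities $m_e\in\mathbb N$ is \textit{stationary} if $\sum_{e\ni v}m_eu_{v,e}=0$ for all $v$. It is \textit{embedded} if the associated map $\Gamma\to M$ is injective.
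\end{definition}

\begin{lemma}\label{lem:noclosed}
The image of a net free of tangencies contains no closed geodesic.
\end{lemma}

\begin{proof}
Suppose it contains a closed geodesic $c$. The set of $t$ for which $c'(t)$ lies on none of the velocity arcs is open. For such $t$ we have $c(t)=\gamma_e(s)$ for some $e$ and $s$, with linearly independent velocities. Such pairs $(t,s)$ are isolated, so the set is countable, hence empty. The circle $c'$ is therefore covered by finitely many disjoint compact arcs. It must lie in one of them, which is impossible.
\end{proof}

\begin{definition}
A \textit{framework} is a $\Gamma$-net, without multiplicities, in which each $\gamma_e'$ is an injective curve in $SM$ and the endpoints of each $\gamma_e$ are not conjugate along it. An edge is \textit{minimal} if it is minimizing and its endpoints are not in each other's cut locus.
\end{definition}

If the vertices of a framework are moved slightly, its edges follow smoothly and it remains a framework. We call this a \textit{move}. Minimal edges stay minimal under small moves. The edge lengths form a smooth map $\ell=(\ell_e)$ from a neighborhood of $x=(x_v)$ in $M^V$ to $\R^E$. Put
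\[
T_V=\bigoplus_{v\in V}T_{x_v}M,\qquad L_w=\sum_{e\in E}w_e\ell_e\quad(w\in\R^E).
\]
The gradient of $L_w$ at the vertex $v$ is $-\sum_{e\ni v}w_eu_{v,e}$. For positive weights $w$ we define $\mu(G,w)$ as in the introduction. Let $\kk$ be the space of Killing fields of $M$. Each $\ell_e$ is annihilated by $\kk$.

\begin{definition}
A \textit{flex} is an element of $\ker d\ell\subset T_V$. A \textit{stress} is a vector $w\in\R^E$ with $dL_w=0$ at $x$.
\begin{itemize}
\item A framework is \textit{rigid} if restriction to the vertices maps $\kk$ isomorphically onto $\ker d\ell$.
\item A stress $w$ is \textit{nondegenerate} if restriction maps $\kk$ isomorphically onto $\ker\Hess L_w$.
\item A framework is \textit{good} if it is rigid and has a nondegenerate stress with all entries positive.
\end{itemize}
\end{definition}

Suppose $\kk\to T_V$ is injective. A \textit{slice} is a small submanifold $\Sigma\subset M^V$ through $x$ that is complementary to the image of $\kk$. A critical point of $L_w|_\Sigma$ is a critical point of $L_w$. It is nondegenerate on $\Sigma$ in the usual sense exactly when $w$ is a nondegenerate stress there.

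\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] A rigid framework stays rigid under small moves, and each of its stresses extends to a continuous family of stresses of the moved frameworks. Nondegeneracy, positivity and goodness therefore persist.
\item[(ii)] If $w$ is a nondegenerate stress, then every $w'$ near $w$ is a nondegenerate stress after a move that tends to zero as $w'\to w$. In particular, a rigid framework with a nonnegative nondegenerate stress becomes good after an arbitrarily small move.
\item[(iii)] If $w$ is a stress and $\omega$ is a nondegenerate stress, then $w+t\omega$ is nondegenerate for all small $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the dimension of $\ker d\ell$ is upper semicontinuous and is at least $\dim\kk$ near $x$. So $d\ell$ has locally constant rank, and the stresses form a vector bundle. Part (ii) is the implicit function theorem on a slice. For (iii), the determinant of $\Hess L_{w+t\omega}$ on a slice is a polynomial in $t$ with nonzero leading coefficient.
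\end{proof}

The next two lemmas use a standard fact.

\medskip
\noindent$(*)$ \textit{Let $C$ be a submanifold of critical points of a function $L$, with $T_xC=\ker\Hess_xL$. If $x$ is a nondegenerate critical point of $f|_C$, then for small $t>0$ the function $L+tf$ has a nondegenerate critical point $x_t$, and $x_t\to x$ as $t\to0$.}
\medskip

\noindent To see this, take coordinates $(p,q)$ with $C=\{q=0\}$ and solve $\partial_q(L+tf)=0$ for $q=O(t)$. The remaining function of $p$ is $\mathrm{const}+tf(p,0)+O(t^2)$ in $C^2$.

\begin{lemma}\label{lem:attach}
Let $w$ be a nondegenerate stress of $G$. Add to $G$ a set $S$ of vertices and some edges, with weights $\alpha$ on the new edges. Suppose that $L_\alpha$, as a function of the vertices in $S$ alone, is at a nondegenerate critical point. Then for small $t>0$, the vector $(w,t\alpha)$ is a nondegenerate stress after a move that tends to zero with $t$.
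\end{lemma}

\begin{proof}
Let $\Sigma$ be a slice for $G$. Apply $(*)$ on $\Sigma\times M^S$ with $L=L_w$, $f=L_\alpha$ and $C=\{x\}\times M^S$.
\end{proof}

\begin{lemma}\label{lem:subdivide}
Let $G$ be good, with positive nondegenerate stress $w$. Let $e=ab$ be an edge and let $s_1,\dots,s_n$ be distinct vertices other than $a,b$. Then one can subdivide $e$ by a new vertex $v$, as close as we wish to a given interior point, and add minimal edges $vs_1,\dots,vs_n$, so that the framework is good after an arbitrarily small move. Its positive nondegenerate stress is arbitrarily close to $w$, where both halves of $e$ get the weight $w_e$ and the edges $vs_i$ get weight zero.
\end{lemma}

\begin{proof}
Choose $x_v$ on $\gamma_e$, not conjugate to either endpoint. Using Lemma~\ref{lem:basic}(i), move the $s_i$ slightly so that there are minimal edges $vs_i$, their directions $u_i$ at $x_v$ form a basis, and $u_1$ is not tangent to $\gamma_e$. As $s_1$ moves away from $x_v$ along its geodesic, the Hessian of $\dist(\cdot,x_{s_1})$ at $x_v$ strictly decreases on $u_1^\perp$, by the index lemma. So we may also assume that $h=\dist(\gamma_e(\cdot),x_{s_1})$ has $h''\ne0$ at $x_v$.

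The new framework is rigid. Indeed, a flex that preserves $\ell_{av}$ and $\ell_{vb}$ preserves $\ell_{ab}$, so it is Killing on the old vertices. Its value at $v$ is then determined by the edges $vs_i$.

The function $D=\ell_{av}+\ell_{vb}-\ell_{ab}$ vanishes, together with its differential, whenever $v$ lies on the segment $ab$. Its Hessian in the directions normal to the segment is nondegenerate, because $a$ and $b$ are not conjugate. Apply $(*)$ on $\Sigma\times M$, where $\Sigma$ is a slice for $G$, with
\[
L=L_w+w_eD,\qquad C=\{x\}\times\gamma_e,\qquad f=\ell_{vs_1}-\lambda\,\ell_{av}.
\]
Here $\gamma_e$ is parametrized from $a$, and $\lambda$ is the value of $h'$ at $x_v$. We get a nonnegative nondegenerate stress, and Lemma~\ref{lem:basic}(ii) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:finish}
Let $G$ be good, with positive nondegenerate stress $w$. An arbitrarily small move turns $G$ into a stationary net $G'$ free of tangencies, with $\mu(G')$ arbitrarily close to $\mu(G,w)$. If $n\ge3$ and all edges of $G$ are minimal, then $G'$ can be taken embedded.
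\end{lemma}

\begin{proof}
For almost every small move, the vertices are distinct and no vertex lies on the complete geodesic extending an edge not incident to it. Of two distinct edges, each has an endpoint not shared with the other. Hence they lie on different geodesics, and the net is free of tangencies.

Suppose that $n\ge3$ and all edges are minimal. Two edges with a common vertex leave it in different directions and stay away from its cut locus, so they meet only there. If $e$ and $ab$ have no common vertex, fix $\gamma_e$ and $x_a\notin\gamma_e$. The points $x_b$ for which a minimal edge $ab$ meets $\gamma_e$ lie in the image under $\exp_{x_a}$ of a cone over a curve. This is a null set. So almost every small move gives an embedded net.

These properties and goodness persist under further small moves. By Lemma~\ref{lem:basic}(ii) we can now replace the stress by a nearby positive rational vector. Multiplying by a common denominator gives the multiplicities.
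\end{proof}

\section{Proof of Main Theorem}\label{sec-3}

Fix $x_0\in M$ and a small strongly convex ball $B$ around it. We take $B$ so small that every geodesic segment in $B$ is minimal, and that for distinct $y,p\in B$ the Hessian of $\dist(\cdot,p)$ at $y$ is positive definite orthogonally to the gradient.

A \textit{star} consists of a center $y\in B$ and minimal edges to $n+1$ points of $B$, whose directions $u_0,\dots,u_n$ at $y$ positively span $T_yM$. Up to scale there is exactly one linear relation $\sum\alpha_iu_i=0$, and we take all $\alpha_i>0$. We call $\alpha$ the \textit{star weights}. As a function of the center, $L_\alpha$ has a critical point at $y$ with positive definite Hessian. A flex that vanishes at the ends of a star vanishes at its center.

Let $P=\{p_0,\dots,p_n\}\subset B$ be the image under $\exp_{x_0}$ of the vertices of a small regular simplex centered at $0$. Choose a convex ball $U\ni x_0$ such that every $y\in\overline U$ is the center of a star with ends $P$. This remains true after the small moves of $P$ made below, so we keep the same notation.

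\begin{proposition}\label{prop:core}
There is a number $N(n)$ with the following property. There is a good framework $G$ with at most $N(n)$ vertices, which contains $P$ and has no edge with both ends in $P$. Suppose in addition that $v\in S_{x_0}M$ is recurrent and that its forward orbit equidistributes with respect to an ergodic probability measure $\nu$. Then $G$ and its positive nondegenerate stress $w$ can be chosen with $\mu(G,w)$ arbitrarily close to $\bar\nu$.
\end{proposition}

\begin{proposition}\label{prop:graph}
For all $n$ and $N$ there is a number $k$ with the following property. Let $G$ be a good framework with at most $N$ vertices that contains $P$, and let $w$ be a positive nondegenerate stress. Let $U'\subset U$ be nonempty and open, and let $\Gamma$ be $k$-connected. Then there is a good framework $G'$ modelled on $\Gamma$, with a vertex in $U'$ and a positive nondegenerate stress $w'$, such that $\mu(G',w')$ is arbitrarily close to $\mu(G,w)$. If all edges of $G$ are minimal, so are all edges of $G'$.
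\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:core}]
\textbf{Step 1. Test frameworks.}
For $z\in M$, let $\mathcal D_z$ be the set of unit speed geodesics $\gamma:[0,T]\to M$, $T>0$, with $\gamma(0)\in U$, $\gamma(T)=z$ and $\gamma'$ injective. Their final velocities form a nonempty open subset of $S_zM$.

We use two types of \textit{test frameworks} $H$. Both contain $P$, and the other vertices are called \textit{interior}. Different vertices may occupy the same point.
\begin{itemize}
\item \textit{Type 1.} Take distinct points $y,y'\in U$, the stars joining them to $P$, and the minimal edge $yy'$.
\item \textit{Type 2.} Take $z\in M$ and $\gamma_0,\dots,\gamma_n\in\mathcal D_z$, where $\gamma_1,\dots,\gamma_n$ have linearly independent final velocities. On an initial piece of $\gamma_j$ inside $U$, choose points $y_j$ and then $y_j'$, neither conjugate to $z$ along $\gamma_j$. Join $y_j$ and $y_j'$ to $P$ by stars, and add the edges $y_jy_j'$, $y_j'z$, $y_jz$ along $\gamma_j$.
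\end{itemize}
In Type 2 consider the function
\[
D_j=\ell_{y_jy_j'}+\ell_{y_j'z}-\ell_{y_jz}.
\]
It vanishes, together with its differential, when $y_j'$ lies on the segment $y_jz$. Its Hessian in $y_j'$, normal to $\gamma_j$, is $\ell_{y_jy_j'}^{-1}\mathrm{Id}+O(1)$. We take $y_j'$ so close to $y_j$ that this is positive definite. Then $\Hess D_j\ge0$, and
\begin{equation}\label{eq:kerD}
\begin{split}
X\in\ker\Hess D_j\iff{}&X_{y_j}^\perp,\ X_{y_j'}^\perp,\ X_z^\perp\text{ are values of}\\
&\text{one normal Jacobi field along }\gamma_j.
\end{split}
\end{equation}
Here $\perp$ denotes the component normal to the geodesic in question.

A test framework has at most $2n+3$ interior vertices, and each of its edges has an end in $U$. A flex vanishing on $P$ is zero.

Let $\Omega(H)$ be the vector space of weights $\omega$ for which the gradient of $L_\omega$ vanishes at the interior vertices. Let $Q_\omega$ be the covariant Hessian of $L_\omega$ in all the vertices. Let $\Omega^+(H)\subset\Omega(H)$ be the open convex cone on which $Q_\omega$ is positive definite in the interior variables. This cone is nonempty. Indeed, take the sum of all the star weights and, in Type 2, of the weights of all the $D_j$. An interior null vector vanishes at the centers of the stars. By \eqref{eq:kerD} its value at $z$ is parallel to every $\gamma_j'$, so it vanishes there too.

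For $X\in T_P$ and $\omega\in\Omega^+(H)$, let $E_\omega X$ be the unique extension of $X$ to the vertices of $H$ that minimizes $Q_\omega$. Let $q_\omega(X)$ be the minimum value. Define subspaces of $T_P$ by
\[
\begin{aligned}
A(H)&=\{X: X\text{ extends to a flex of }H\},\\
A'(H,\omega,\omega')&=\{X: E_\omega X=E_{\omega'}X\}.
\end{aligned}
\]

\medskip\noindent\textbf{Step 2. If $X\in A(H)$ for all $H$, then $X$ is the restriction of a Killing field.}
The star at $y\in U$ determines the value $\hat X(y)$ of the extension at $y$, and $\hat X$ is a smooth vector field on $U$. By Type 1, $\langle\hat X,\gamma'\rangle$ is constant along every geodesic segment $\gamma$ in $U$.

Fix $z$ and $\gamma_1,\dots,\gamma_n\in\mathcal D_z$ with independent final velocities, and let $\gamma_0$ range over $\mathcal D_z$. By Type 2 there is a unique $Y(z)\in T_zM$ with
\[
\langle Y(z),\gamma'(T)\rangle=\langle\hat X(\gamma(0)),\gamma'(0)\rangle\qquad\text{for all }\gamma\in\mathcal D_z.
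\]
The field $Y$ is smooth, since near $z$ it is determined by $n$ smoothly varying geodesics issuing from $y_1,\dots,y_n$. Using short geodesics we see that $Y=\hat X$ on $U$. Differentiating in $T$ gives $\langle\nabla_uY,u\rangle=0$ for $u$ in an open subset of $S_zM$, hence for all $u$. So $Y$ is Killing.

Finally, both $X_{p_i}$ and $Y(p_i)$ extend $Y(y)$ to a flex of the edge $yp_i$, for every $y\in U$. Their difference is orthogonal to an open set of directions, so $X=Y|_P$.

\medskip\noindent\textbf{Step 3. If $X\in A'(H,\omega,\omega')$ for all $H,\omega,\omega'$, then $X$ is the restriction of a Killing field.}
For each $H$ the extension $X^H=E_\omega X$ is independent of $\omega\in\Omega^+(H)$. Thus $Q_\omega(X^H,Z)=0$ for all interior vectors $Z$ and all $\omega\in\Omega^+(H)$. By linearity this holds for all $\omega\in\Omega(H)$. In other words, at each interior vertex $y$,
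\begin{equation}\label{eq:lin}
\sum_{e\ni y}\omega_e\,\delta u_{y,e}=0\qquad\text{for all }\omega\in\Omega(H).
\end{equation}
Here $\delta u_{y,e}$ is the covariant derivative of $u_{y,e}$ in the direction $X^H$. It equals $J'(0)$, where $J$ is the normal Jacobi field along $e$, parametrized from $y$, whose end values are the normal components of $X^H$.

Apply \eqref{eq:lin} to the star weights at $y\in U$. Since the star has positive definite Hessian, $X^H_y$ equals a vector $\hat X(y)$ that is independent of $H$ and smooth in $y$. Also $\sum\alpha_i\delta u_i=0$. As $\sum\alpha_iu_i=0$ is the only linear relation among the $u_i$, there is a linear map $B_y$ of $T_yM$ with $B_yu_i=\delta u_i$ for all $i$.

In a framework of Type 1, write the direction of the edge $yy'$ at $y$ as $u=\sum c_iu_i$. Give this edge weight $1$, give the edges of the star at $y$ the weights $-c_i$, and do the same at $y'$. These weights lie in $\Omega(H)$, so \eqref{eq:lin} gives $\delta u=B_yu$. Every unit vector $u$ arises in this way, and $\delta u\perp u$. Hence $B_y$ is skew-symmetric.

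Moreover, $B_yu$ does not depend on the position of $y'$ along the geodesic $\gamma$ with $\gamma'(0)=u$. Therefore, as long as $\gamma$ stays in $U$, the field $\hat X^\perp$ agrees with the normal Jacobi field $J_\gamma$ defined by
\begin{equation}\label{eq:J}
J_\gamma(0)=\hat X(y)^\perp,\qquad J_\gamma'(0)=B_yu.
\end{equation}
It follows that $\nabla_u\hat X-B_yu$ is parallel to $u$ for every $u$. So $\nabla\hat X-B_y$ is scalar, and
\begin{equation}\label{eq:conf}
\langle\nabla_u\hat X,u\rangle=\sigma(y)\qquad(y\in U,\ u\in S_yM)
\end{equation}
for some function $\sigma$.

Now apply \eqref{eq:lin} to the weights of $D_j$ in Type 2. By \eqref{eq:kerD}, the component of $X^H_z$ normal to $\gamma_j$ is the final value of $J_{\gamma_j}$. As in Step 2, we obtain a smooth vector field $Y$ on $M$, equal to $\hat X$ on $U$, with
\[
Y(z)^\perp=J_\gamma(T)\qquad\text{for all }z\in M,\ \gamma\in\mathcal D_z.
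\]

We claim that $Y$ is Killing. Consider the Lie derivative of the connection,
\[
K(u,u')=\nabla^2_{u,u'}Y+R(Y,u)u',
\]
which is symmetric in $u,u'$. The Jacobi equation gives $K(u,u)\wedge u=0$ for $u$ in an open subset of each $S_zM$. This is a polynomial identity, so it holds for all $u$. Hence $K(u,u)=2\psi(u)u$ for a $1$-form $\psi$; that is, $Y$ is a projective field. Polarizing and taking the trace in $u'$ gives $d(\dv Y)=(n+1)\psi$. Along a unit speed geodesic, the derivative of $\langle\nabla_{\gamma'}Y,\gamma'\rangle$ is $\langle K(\gamma',\gamma'),\gamma'\rangle=2\psi(\gamma')$. We thus recover the classical first integral of the geodesic flow associated with a projective field,
\[
I(u)=\langle\nabla_uY,u\rangle-\frac{2}{n+1}\dv Y .
\]
By \eqref{eq:conf}, $I=\frac{1-n}{n+1}\sigma(y)$ on $S_yM$ for $y\in U$. Any two points of $U$ are joined by a geodesic, so $\sigma$ is constant.

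For arbitrary $z$, the function $I$ takes the value $\frac{1-n}{n+1}\sigma$ on the final velocities of $\mathcal D_z$, and hence on all of $S_zM$. So $\langle\nabla_uY,u\rangle$ is independent of $u\in S_zM$, and the formula for $I$ shows that it equals $\sigma$. Thus $\langle Y,\gamma'\rangle$ is an affine function with slope $\sigma$ along every geodesic. Recurrent geodesics exist because $M$ has finite volume, so $\sigma=0$. This proves the claim.

Along the edge $yp_i$, the normal Jacobi field with end values $\hat X(y)^\perp$ and $X_{p_i}^\perp$ has the initial data \eqref{eq:J}. Hence $(X_{p_i}-Y(p_i))^\perp=0$. Varying $y\in U$ gives $X=Y|_P$.

\medskip\noindent\textbf{Step 4. A rigid framework with a nondegenerate stress.}
Since $\dim T_P=n(n+1)$, each of the intersections in Steps 2 and 3 is attained by at most $n(n+1)$ subspaces. So there is a nonempty list of at most $2n(n+1)$ triples $(H_r,\omega_r,\omega_r')$ such that
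\[
\bigcap_rA(H_r)\subset\kk|_P,\qquad \bigcap_rA'(H_r,\omega_r,\omega_r')\subset\kk|_P .
\]
Let $G_0$ consist of three copies of each $H_r$, with all copies glued along $P$. It has at most $n+1+6n(n+1)(2n+3)$ vertices.

A Killing field that vanishes on $P$ vanishes on $U$, by the stars, and hence on $M$. A flex of $G_0$ agrees on $P$ with a Killing field, and so agrees with it at all vertices. Therefore $G_0$ is rigid.

Give the three copies of $H_r$ the weights
\[
\omega_r+\omega_r',\qquad-\omega_r,\qquad-\omega_r'.
\]
The gradients at $P$ cancel, so this is a stress $\omega$ of $G_0$. Its Hessian is definite in the interior variables of each copy. Eliminating these variables identifies $\ker\Hess L_\omega$ with the kernel of the quadratic form
\[
\sum_r\bigl(q_{\omega_r+\omega_r'}-q_{\omega_r}-q_{\omega_r'}\bigr)
\]
on $T_P$. The minimum of a sum is at least the sum of the minima, with equality only when the minimizers agree. So the $r$-th term is nonnegative and vanishes exactly on $A'(H_r,\omega_r,\omega_r')$. Hence $\ker\Hess L_\omega$ has dimension at most $\dim\kk$. It contains the restrictions of all Killing fields, so $\omega$ is nondegenerate.

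\medskip\noindent\textbf{Step 5. Correcting small errors.}
We will use the following claim twice.

\medskip
\noindent\textit{Claim. Let $F$ be rigid and have a nondegenerate stress. Let $F_j\supset F$ be frameworks on one fixed graph. Suppose each new vertex is the center of a specified star with ends in $F$, and that these stars converge to stars as $j\to\infty$. Let $w\ge0$ be a fixed weight vector, positive on every edge outside these stars, such that $dL_w\to0$ on $F_j$. Then for large $j$, an arbitrarily small move makes $F_j$ good, with a positive nondegenerate stress that tends to $w$ as $j\to\infty$.}
\medskip

The stars make $F_j$ rigid. Their directions positively span, uniformly in $j$. So we can add positive weights tending to zero on their edges, in such a way that the gradient vanishes at all new vertices. What remains of the differential is a covector at the vertices of $F$ that tends to zero and annihilates $\kk$. Since $F$ is rigid, this covector equals $dL_{\beta_j}$ for weights $\beta_j\to0$ on the edges of $F$. Subtracting $\beta_j$ gives a positive stress of $F_j$ that tends to $w$.

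By Lemma~\ref{lem:attach}, applied with the star weights, $F_j$ has a nondegenerate stress after an arbitrarily small move. The positive stress persists under this move. Lemma~\ref{lem:basic}(iii) now proves the claim.

We also need a simple observation. Let $\gamma$ be a forward recurrent geodesic, with $\gamma'$ injective on $[t_0,t_1]$, where $t_0<t_1$. Then there are times $T_j>t_1$ such that
\begin{equation}\label{eq:rec}
\gamma'(T_j)\to\gamma'(t_0)\quad\text{and}\quad\gamma|_{[t_1,T_j]}\text{ is an admissible edge of a framework}.
\end{equation}
If $\gamma$ is not periodic, take return times $T_j\to\infty$. If it has least period $\tau$, take $T_j\to t_0+\tau$. In both cases a slight change of $T_j$ avoids conjugate points.

\medskip\noindent\textbf{Step 6. Making the weights positive.}
The map that sends the two endpoints of an edge to its initial unit velocity is a submersion. By Poincar\'e recurrence, after almost every small move of $G_0$, all its edges lie on geodesics that are recurrent in both directions. Make such a move. By Lemma~\ref{lem:basic}(i), $G_0$ is still rigid and has a nondegenerate stress.

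Let $e=yq$ be an edge with $y\in U$, and extend it to a geodesic $\gamma$ with $\gamma(0)=y$ and $\gamma(\ell_e)=q$. Choose $s>0$ so small that $\gamma([-s,0])\subset U$ and $\gamma'$ is injective on $[-s,\ell_e]$. Apply \eqref{eq:rec} with $t_0=-s$ and $t_1=\ell_e$. Add the vertex $a_e=\gamma(T_j)$, the edge $qa_e=\gamma|_{[\ell_e,T_j]}$, and the minimal edge $a_ey$.

If $q\notin P$, also join $a_e$ to $P$ by a star. If $q\in P$, use instead the star with ends $(P\setminus\{q\})\cup\{y\}$, which contains the edge $a_ey$. This keeps the graph simple. It is a star for large $j$, because $y$ and $q$ lie in the same direction from $\gamma(-s)$.

Do this for every edge $e$ of $G_0$. Give weight $1$ to the three sides of each triangle $yqa_e$, and weight $0$ to the other new edges. The triangle has no corner at $q$, and its angles at $y$ and $a_e$ tend to $\pi$. So $dL_w\to0$. The claim of Step 5 yields a good framework $G_1$. Its number of vertices is bounded in terms of $n$, and it has no edge with both ends in $P$.

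\medskip\noindent\textbf{Step 7. Approximating $\nu$.}
Let $\gamma'(0)=v$ and choose $s>0$ with $\gamma([0,2s])\subset U$. Apply \eqref{eq:rec} with $t_0=0$ and $t_1=2s$. Add to $G_1$ the vertices
\[
a=\gamma(T_j),\qquad b=\gamma(s),\qquad c=\gamma(2s),
\]
their stars to $P$, the minimal edges $ab$ and $bc$, and the edge $ca=\gamma|_{[2s,T_j]}$. Use a positive stress on $G_1$, a constant weight $W$ on the triangle $abc$, and weight $0$ on the new stars. For each fixed $W$, the claim of Step 5 applies.

As $j\to\infty$, the normalized measure of the triangle tends to $\bar\nu$, whether or not $\gamma$ is periodic. Its weighted length is at least $Ws$. Choosing first $W$ and then $j$ large gives the required framework.
\end{proof}

For Proposition~\ref{prop:graph} we use the following published results. A configuration in $\R^d$ is \textit{generic} if its coordinates are algebraically independent over $\mathbb Q$. A straight-line framework in $\R^d$ is \textit{globally rigid} if its edge lengths determine it up to congruence.
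\begin{itemize}
\item (Mader~\cite{Mader}.) For every $r$, each graph of sufficiently large minimum degree contains a subdivision of the complete graph $K_r$.
\item (K\"uhn--Osthus~\cite{KO}.) For every $m$ there is $k$ such that the vertices of each $k$-connected graph can be split into nonempty sets $W_1,W_2$, both inducing $m$-connected graphs, so that every vertex of $W_1$ has at least $m$ neighbors in $W_2$.
\item (Vill\'anyi~\cite{Villanyi}.) Every generic realization in $\R^d$ of a $d(d+1)$-connected graph is infinitesimally rigid and globally rigid.
\item (Gortler--Healy--Thurston~\cite{GHT}.) Let $x$ be a generic, globally rigid realization in $\R^d$ of a graph with at least $d+2$ vertices. Then there are real edge weights $c$ such that the kernel of the Laplacian $(\Delta_cf)_v=\sum_{uv\in E}c_{uv}(f_v-f_u)$ consists exactly of the affine functions of $x$.
\end{itemize}

\begin{lemma}\label{lem:flat}
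Let $\Lambda$ be an $n(n+1)$-connected graph with vertex set $S\sqcup P'$, where $|P'|=n+1$. There are an injective realization $x$ of $\Lambda$ in $\R^n$ and positive weights $\alpha$ with the following properties. The function $L_\alpha$ of the vertices in $S$ is at a nondegenerate critical point, and every flex vanishing on $P'$ is zero.
\end{lemma}

\begin{proof}
Given weights $c$ and positions $x|_{P'}$, consider the equations $(\Delta_cx)_v=0$ for $v\in S$. When the $S\times S$ block of $\Delta_c$ is invertible, they determine $x$. This defines a rational map $\Phi:(c,x|_{P'})\mapsto x$.

Every generic $x$ lies in the image of $\Phi$. To see this, take $c$ from the theorem of Gortler--Healy--Thurston. Suppose $f$ vanishes on $P'$ and $\Delta_cf$ vanishes on $S$. Then $\Delta_cf$ is supported on the affinely independent set $P'$ and is orthogonal to all affine functions, so it is zero. Thus $f$ is affine and vanishes on $P'$, so $f=0$. Hence the block is invertible.

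By Vill\'anyi's theorem with $d=n$ and $d=2$, the following conditions hold outside a proper algebraic set of configurations:
\begin{itemize}
\item $x$ is injective, and $x|_{P'}$ is affinely independent;
\item $x$ is infinitesimally rigid in $\R^n$;
\item its projection to each coordinate plane is infinitesimally rigid in $\R^2$.
\end{itemize}
Since $\Phi$ has dense image, they hold at $\Phi(c,x|_{P'})$ for a dense set of arguments. Choose such an argument with all $c_{uv}>0$, and put $\alpha_{uv}=c_{uv}|x_u-x_v|$. Then $L_\alpha$ is critical in the variables $S$, and a flex vanishing on $P'$ is zero.

For $X$ vanishing on $P'$ we have
\[
\Hess L_\alpha(X,X)=\sum_{uv}c_{uv}\,\bigl|(X_u-X_v)^\perp\bigr|^2 .
\]
If this is zero, then $X_u-X_v$ is parallel to $x_u-x_v$ for every edge. Project to a coordinate plane and rotate each vector $X_v$ by a right angle. The result is a flex of the projected framework that vanishes at two distinct points, so it is zero. This holds for every coordinate plane, so $X=0$.
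\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
Let $G^+$ be the graph obtained from $G$ by adding a set $P'$ of $n+1$ vertices, each joined to all of $P$. Choose $m\ge n(n+1)$ so that minimum degree $m$ forces a subdivision of $K_{N+n+1}$. Let $k$ be given by the K\"uhn--Osthus theorem for this $m$, and split the vertices of $\Gamma$ into $W_1$ and $W_2$ accordingly.

The graph induced on $W_1$ contains a subdivision $\Gamma_0$ of $G^+$. Identify the vertices of $G^+$ with the corresponding vertices of $\Gamma_0$. Let $S\supset W_2$ be the set of vertices of $\Gamma$ outside $\Gamma_0$. Every vertex of $W_1$ has at least $m$ neighbors in $W_2$. So the graph $\Lambda$ induced on $S\cup P'$ is $m$-connected.

Take $x$ and $\alpha$ from Lemma~\ref{lem:flat}, and discard the edges with both ends in $P'$. Pick $y\in U'$, identify $T_yM$ isometrically with $\R^n$, and place each $v\in S\cup P'$ at $\exp_y(\varepsilon x_v)$, using minimal edges. After rescaling by $\varepsilon^{-1}$, the metric converges smoothly to the Euclidean one. Fix $\varepsilon$ small. By the implicit function theorem, after a slight adjustment of $S$, both conclusions of Lemma~\ref{lem:flat} hold in $M$, and all these vertices lie in $U'$. The conclusions persist under small moves of $P'$, if $S$ is adjusted again.

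We now enlarge $G$ in four stages.
\begin{enumerate}
\item Attach the stars from $P'$ to $P$, using Lemma~\ref{lem:attach}. This gives a good framework on $G^+$.
\item Attach $S$, using Lemma~\ref{lem:attach} with the weights $\alpha$. The result is rigid, because a flex of the attached part is determined by its values on $P'$. So it is good.
\item Insert the subdividing vertices of $\Gamma_0$ one at a time, using Lemma~\ref{lem:subdivide}. Join each of them to $n$ of its neighbors in $S$. We now have a good framework on a spanning subgraph of $\Gamma$.
\item Move the vertices slightly so that every pair is joined by a minimal edge. Add the remaining edges of $\Gamma$ as minimal edges of weight zero. Rigidity is preserved, and Lemma~\ref{lem:basic}(ii) makes the framework good.
\end{enumerate}
In each of these finitely many operations, the move, the change of the old weights and the weights of the added edges can be made arbitrarily small. Subdivision itself does not change the measure. Hence the measure changes arbitrarily little. All added edges are minimal, and so are the parts of a subdivided minimal edge.
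\end{proof}

\begin{proof}[Proof of Main Theorem]
(a) Let $k(n)$ be given by Proposition~\ref{prop:graph} for $N=N(n)$, and let $\Gamma$ be $k(n)$-connected. Given a nonempty open set $O\subset M$, choose $x_0\in O$ and put $U'=U\cap O$. Propositions~\ref{prop:core} and~\ref{prop:graph}, followed by Lemma~\ref{lem:finish}, give a stationary $\Gamma$-net free of tangencies with a vertex in $O$.

If $\nu$ is ergodic, then $\nu$-almost every $v$ is recurrent and has an equidistributed forward orbit. Take $x_0$ to be the base point of such a vector. The same three statements then give nets $G$ with $\mu(G)$ arbitrarily close to $\bar\nu$.

(b) For each $x_0\in M$, take $U$, $P$ and a good framework $G$ as in Proposition~\ref{prop:core}. Each edge has at most one end in $P$, so Lemma~\ref{lem:subdivide} applies to it with $s_1,\dots,s_n\in P$. The same is true of its parts. Apply the lemma repeatedly, until the original edges are cut into pieces shorter than the injectivity radius of $M$. We obtain a good framework that contains $P$ and has only minimal edges.

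Finitely many of the balls $U$ cover $M$. Let $N$ be the largest number of vertices among the corresponding frameworks, and let $k(M,g)$ be given by Proposition~\ref{prop:graph} for this $N$. Every nonempty open set $O$ meets one of these balls. For any $k(M,g)$-connected graph $\Gamma$, Proposition~\ref{prop:graph} gives a good framework on $\Gamma$ with minimal edges and a vertex in $O$. By Lemma~\ref{lem:finish}, a small move turns it into an embedded stationary $\Gamma$-net free of tangencies.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BM} K. Burns and V. S. Matveev, \textit{Open problems and questions about geodesics}, arXiv:1308.5417.

\bibitem{Cheng} H. Y. Cheng, \textit{Stable geodesic nets in convex hypersurfaces}, J. Geom. Anal. 34 (2024).

\bibitem{CW} R. Connelly and W. Whiteley, \textit{Second-order rigidity and prestress stability for tensegrity frameworks}, SIAM J. Discrete Math. 9 (1996), 453--491.

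\bibitem{GHT} S. J. Gortler, A. D. Healy and D. P. Thurston, \textit{Characterizing generic global rigidity}, Amer. J. Math. 132 (2010), 897--939.

\bibitem{HM} J. Hass and F. Morgan, \textit{Geodesic nets on the 2-sphere}, Proc. Amer. Math. Soc. 124 (1996), 3843--3850.

\bibitem{Irie} K. Irie, \textit{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015), 357--363.

\bibitem{KO} D. K\"uhn and D. Osthus, \textit{Partitions of graphs with high minimum degree or connectivity}, J. Combin. Theory Ser. B 88 (2003), 29--43.

\bibitem{LiS} X. Li and B. Staffa, \textit{On the equidistribution of closed geodesics and geodesic nets}, arXiv:2205.13694.

\bibitem{LS} Y. Liokumovich and B. Staffa, \textit{Generic density of geodesic nets}, Selecta Math. (N.S.) 30 (2024), Art. 14.

\bibitem{LU} X. Liu and R. Ures, \textit{A smooth closing lemma for geodesic flows on closed surfaces}, arXiv:2612.39613.

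\bibitem{LF} L. A. Lyusternik and A. I. Fet, \textit{Variational problems on closed manifolds}, Dokl. Akad. Nauk SSSR 81 (1951), 17--18.

\bibitem{Mader} W. Mader, \textit{Homomorphieeigenschaften und mittlere Kantendichte von Graphen}, Math. Ann. 174 (1967), 265--268.

\bibitem{NP} A. Nabutovsky and F. Parsch, \textit{Geodesic nets: some examples and open problems}, arXiv:1904.00483.

\bibitem{NR} A. Nabutovsky and R. Rotman, \textit{Shapes of geodesic nets}, Geom. Topol. 11 (2007), 1225--1254.

\bibitem{OAI} OpenAI, \textit{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, September 2026.

\bibitem{SC} \textit{A solution to the closed geodesic problem for simply connected manifolds}, preprint, arXiv:2612.26942.

\bibitem{Staffa} B. Staffa, \textit{Weyl law for 1-cycles}, preprint, 2024.

\bibitem{Talipov} T. Talipov, \textit{Generic density of stationary geodesic nets that are not closed geodesics}, arXiv:2510.02588.

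\bibitem{Tutte} W. T. Tutte, \textit{How to draw a graph}, Proc. London Math. Soc. (3) 13 (1963), 743--767.

\bibitem{Villanyi} S. Vill\'anyi, \textit{Every $d(d+1)$-connected graph is globally rigid in $\R^d$}, J. Combin. Theory Ser. B (2025); arXiv:2312.02028.

\end{thebibliography}

\end{document}
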